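# On Schwartz half-densities and Hecke operators for $\mathrm{Bun}_G$ over local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braverman and Kazhdan conjectured that Schwartz half-densities on the stack of $G$-bundles on a curve over a local field are square integrable. Etingof, Frenkel and Kazhdan conjectured that the Hecke operators on square-integrable half-densities are compact. We prove both statements over $\mathbb F_q((t))$ for every split semisimple group whose Weyl group has order prime to $q$, on every hyperbolic curve, with or without marked points. Resolution of singularities is not assumed.

## 1. Introduction

### 1.1. Half-densities on $\mathrm{Bun}_G$

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a local field $F$. Let $S\subset X(F)$ be a finite set with
$$e:=2g-2+|S|>0,$$
and let $G$ be a split connected semisimple group with Weyl group $W$. Write $\mathrm{Bun}$ for the stack of $G$-bundles on $X$ with Borel reductions at $S$, and $\mathcal H$ for the Hilbert space of square-integrable half-densities on $\mathrm{Bun}(F)$.

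Two conjectures underlie the spectral theory of $\mathcal H$. The first [BK2, Conjecture 3.5(3)] predicts that integration along isomorphism classes sends Schwartz half-densities on the stack to $\mathcal H$. In [KP] this is called the $L^2$-property. The second [EFK1, Conjecture 1.2(1),(2)] predicts that the Hecke operators $H_\lambda(x)$, attached to dominant coweights $\lambda$ and points $x\in X(F)\setminus S$, are commuting compact normal operators on $\mathcal H$.

The results available so far concern rank two. Compactness for $\mathrm{PGL}_2$ was proved in genus zero in [EFK2], and in genus one over $\mathbb C$ in [Kl]. Polishchuk [Po] proved it for $\mathrm{PGL}_2$ in any genus when $\operatorname{char}F\ne2$, assuming $S\neq\emptyset$ in positive characteristic. The $L^2$-property was proved for $\mathrm{PGL}_2$ in genus zero in [KP], and an extension to higher genus is announced in [Po]. Convergence of orbital integrals on very stable bundles of rank two is the main result of [BKP].

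### 1.2. Summary of results

From now on $F=\mathbb F_q((t))$, and its characteristic $p$ does not divide $|W|$.

**Theorem 1.1.** *The orbital integrals of a Schwartz half-density on $\mathrm{Bun}$ converge absolutely almost everywhere and define an element of $\mathcal H$.*

**Theorem 1.2.** *The operators $H_\lambda(x)$ are bounded on $\mathcal H$, commute with each other, and satisfy $H_\lambda(x)^*=H_{-w_0\lambda}(x)$. If $\lambda$ is nonzero on each simple factor of $G$, then $H_\lambda(x)$ is compact.*

We define $\mathcal H$ on the stack, as in [BK2]. For adjoint $G$ it is the space of [EFK1]. We do not treat primes dividing $|W|$. We also leave aside two other assertions made alongside these conjectures: smoothness of orbital integrals on the very stable locus, and vanishing of the common kernel of the Hecke operators.

In Section 3 we show that a linear lower bound on log discrepancies makes a volume form integrable over $F$. Taylor expansions controlled by Frobenius take the place of a resolution. In Section 4 we prove such a bound on the variety of isomorphisms between two families of bundles, which gives Theorem 1.1. In Section 5 we construct one orbital integral $\psi$ that dominates all the others, and use it in the Schur test.

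The contraction argument in Section 5.2 is modelled on [DG] and on the proof of $\kappa$-boundedness in [BKP]. Deducing compactness from dominance of a power of the Hecke correspondence is an idea of [EFK2, Proposition 3.13]. Our truncation of the kernel is a variant of [Po, Lemma 3.6].

## 2. Preliminaries

Let $k=\overline F$, and fix a split maximal torus and a Borel subgroup $T\subset B\subset G$. Since $p\nmid|W|$, the prime $p$ is odd, does not divide $|\pi_1(G_{\rm ad})|$, and exceeds all coefficients of roots in the basis of simple roots. The Lie algebra $\mathfrak g$ is the direct sum of the Lie algebras of the simple factors, and these are irreducible $G$-modules. It carries a nondegenerate invariant symmetric form $(\ ,\ )$.

### 2.1. The Hilbert space

The stack $\mathrm{Bun}$ is smooth with affine diagonal. Each quasi-compact open substack has the form $[Y/\mathrm{GL}_N]$ with $Y$ smooth and quasi-projective, and all its $F$-points lift to $Y$. The tangent complex at $E$ is $R\Gamma(X,\mathfrak p_E)[1]$, where $\mathfrak p_E\subset\mathfrak g_E$ consists of the sections lying in the given Borel subalgebras at $S$. We write $\omega$ for the canonical bundle of $\mathrm{Bun}$.

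**Lemma 2.1.** *The locus where $H^0(\mathfrak p_E)=0$ is dense in $\mathrm{Bun}$.*

*Proof.* We may work over $k$ and take $G$ adjoint. If $S\ne\emptyset$, the normalizer of an Iwahori subgroup at a marked point identifies all components, so one example suffices. For $g=0$, take the trivial bundle: three general Borel subalgebras have zero intersection. For $g\geq1$, a general $T$-bundle of degree zero has $H^0(\mathfrak g_E)=\mathfrak t$, which meets a general Borel subalgebra in zero.

If $S=\emptyset$, then $g\ge2$. Each component contains a general $T$-bundle of minuscule or zero degree, and again $H^0(\mathfrak g_E)=\mathfrak t$. Choose a deformation whose tangent vector has a nonzero component in the $H^1$ of each negative simple root line bundle. No nonzero element of $\mathfrak t$ extends to first order, so $H^0$ vanishes at the generic point of the deformation. ∎

We may therefore fix a dense quasi-compact open substack $\mathrm{Bun}^\circ$ which is a gerbe with finite étale inertia over a smooth variety. The isomorphism classes in $\mathrm{Bun}^\circ(F)$ form an $F$-manifold, on which we integrate densities with the weight $1/|\mathrm{Aut}(E)(F)|$. Then $\mathcal H$ is the space of $L^2$ sections of $|\omega|^{1/2}$. Inequalities between half-densities are understood almost everywhere.

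### 2.2. Orbital integrals

A *chart* is a smooth morphism $\pi:Y\to\mathrm{Bun}$ from a variety. A *test density* is a nonnegative, locally constant, compactly supported section $\varphi$ of
$$\Lambda_Y=|\omega_{Y/\mathrm{Bun}}|\otimes\pi^*|\omega|^{1/2}=|\omega_Y|\otimes\pi^*|\omega|^{-1/2}$$
on $Y(F)$. Its orbital integral is the half-density, possibly infinite,
$$\pi_*\varphi(E)=\int_{Y_E(F)}\varphi,\qquad Y_E=Y\times_{\mathrm{Bun}}\{E\}.$$
Schwartz half-densities are represented by linear combinations of test densities. So Theorem 1.1 says that $\pi_*\varphi\in\mathcal H$ for every $\varphi$.

**Lemma 2.2.** *Let $y\in Y(F)$ and $y'\in Y'(F)$ be points of charts with isomorphic images, and let $O'$ be a neighbourhood of $y'$. There is a compact open neighbourhood $O$ of $y$, whose image lies in that of $O'$, and a map $\varphi\mapsto\varphi'$ from test densities on $O$ to test densities on $O'$, such that $\pi'_*\varphi'=\pi_*\varphi$. Each value $\varphi'(z)$ is the integral of $\varphi$ against a nonnegative, locally constant, compactly supported weight on $Y_{\pi'(z)}(F)$.*

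*Proof.* Both projections of $Y\times_{\mathrm{Bun}}Y'$ are smooth. By the implicit function theorem there is a nonnegative, locally constant, compactly supported fibre density for the projection to $Y$, supported over $O'$, with fibre integrals $1$ near $y$. Multiply the pullback of $\varphi$ by it and push forward to $Y'$. ∎

The same lemma holds for $\mathrm{Bun}\times\mathrm{Bun}$.

### 2.3. Hecke correspondences

Fix $x\in X(F)\setminus S$ and a local coordinate at $x$. Let $\mathcal Z_\lambda$ be the stack of modifications of type exactly $\lambda$ at $x$, with its smooth projections $\pi_1,\pi_2$ to $\mathrm{Bun}$. The relative tangent spaces at $(E,E')$ are $\mathfrak g_E/(\mathfrak g_E\cap\mathfrak g_{E'})$ and $\mathfrak g_{E'}/(\mathfrak g_E\cap\mathfrak g_{E'})$. They are dual under the residue pairing. This gives the isomorphism of Beilinson and Drinfeld [EFK1, Theorem 1.1]
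$$\pi_2^*\omega\cong\pi_1^*\omega\otimes\omega_{\pi_1}^{2}.\tag{2.1}$$
The Hecke operator is $H_\lambda(x)f=\pi_{1*}\pi_2^*f$.

On nonnegative measurable half-densities the standard identities hold by Tonelli's theorem (see [BK1] and [EFK1, §1.2]): operators at distinct points commute, $H_{-w_0\lambda}(x)$ is the transpose of $H_\lambda(x)$, and
$$H_\lambda(x)H_\mu(x)=H_{\lambda+\mu}(x).\tag{2.2}$$

We compactify $\mathcal Z_\lambda$ by galleries (cf. [GL], [Ri]). The segment $[0,\lambda]$ in the apartment passes through facets $\mathbf f_0,\mathbf e_1,\mathbf f_1,\dots,\mathbf e_r,\mathbf f_r$. Using the corresponding parahoric structures at $x$, put
$$\widetilde{\mathcal Z}_\lambda=\mathrm{Bun}_{\mathbf e_1}\times_{\mathrm{Bun}_{\mathbf f_1}}\cdots\times_{\mathrm{Bun}_{\mathbf f_{r-1}}}\mathrm{Bun}_{\mathbf e_r}.$$
Its two projections to $\mathrm{Bun}$ are iterated partial flag bundles, and $\mathcal Z_\lambda$ is open and dense in their fibres. A geometric fibre of $\pi_1$ is a resolution of the Schubert variety $\overline{\mathrm{Gr}}_\lambda$.

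This Schubert variety is normal and Gorenstein, and its canonical forms remain regular on any resolution ([BK1, §2], [BK2, §5]). Hence (2.1) extends to a morphism of line bundles on $\widetilde{\mathcal Z}_\lambda$.

**Lemma 2.3.** *Let $\varphi$ be a test density on $Y$. Regard $Z=\widetilde{\mathcal Z}_\lambda\times_{\pi_2,\mathrm{Bun}}Y$ as a chart via $\pi_1$. There is a test density $\varphi_Z$ such that, for all measurable functions $f\ge0$,*
$$H_\lambda(x)(f\,\pi_*\varphi)\le\pi_{1*}(\pi_2^*f\cdot\varphi_Z).$$

*Proof.* The extension of (2.1) turns the pullback of $\varphi$ into a continuous section of $\Lambda_Z$. Its support is compact because $Z\to Y$ is proper. Bound it by a test density and apply Tonelli's theorem. ∎

## 3. An integrability criterion

### 3.1. Log discrepancies

Call a discrete valuation ring $R$ *geometric* if it is the local ring of a prime divisor on a smooth $k$-variety. The module $\Omega^1_R(\log)$ of logarithmic differentials over $k$ has a basis $d\log x_1,\dots,d\log x_n$. We abbreviate the wedge product of these forms to $d\log x$. A *divisorial valuation* is a positive multiple of the valuation of such a ring.

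Let $V$ be a smooth affine $F$-variety and $\Omega$ a nowhere vanishing section of $\omega_V^2$. Fix generators $c_1,\dots,c_N$ of $F[V]$ and finitely many functions $y_i\in F[V]$. For a divisorial valuation $v$ on the function field of a component of $V_k$, put
$$a(v)=v\big(\Omega/(d\log x)^2\big),\qquad \ell(v)=\max(0,-v(c_1),\dots,-v(c_N)).$$

**Proposition 3.1.** *Suppose there is $\varepsilon>0$ such that $a(v)\ge\varepsilon\ell(v)$ for all divisorial $v$ with all $v(y_i)\geq0$. Then every subset of $V(F)$ on which the $y_i$ are bounded has finite volume for $|\Omega|^{1/2}$.*

For other integrability bounds in characteristic $p$, see [GH]. To prove the proposition we may assume that $\varepsilon$ is rational and that $V$ is connected with an $F$-point. Then $V$ is geometrically integral. Let $K=k(V)$ and $n=\dim V$.

### 3.2. Real valuations

We first extend the hypothesis to all real valuations. The supremum in the following proof is a form of Temkin's Kähler seminorm [Te]. Frobenius was used to study log discrepancies of valuations in [Ca].

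**Lemma 3.2.** *Let $w$ be a real valuation of $K/k$ with $w(y_i)\ge0$ and $\ell(w)=1$. Then there is a separating transcendence basis $z_1,\dots,z_n$ with $w(\Omega/(d\log z)^2)>\varepsilon/2$.*

*Proof.* Suppose not. Choose a rational $r>0$ with $2nr<\varepsilon/2$, and $\eta>0$ with $np\eta<r$. Choose $z$ so that, for $u=\Omega/(d\log z)^2$, the value $w(u)$ is within $2\eta$ of its supremum over all bases. Put $D_i=z_i\partial/\partial z_i$. If $D_if\ne0$, replacing $z_i$ by $f$ divides $u$ by $(D_if/f)^2$. Therefore
$$w(D_if)\ge w(f)-\eta\qquad(f\in K).$$

*Step 1: Taylor series converge.* The projectors of $K=\bigoplus_{0\le b_i<p}z^bK^p$ are polynomials in the $D_i$ over $\mathbb F_p$, of degree at most $n(p-1)$. Iterating this decomposition, for each power $Q$ of $p$ we can write
$$f=\sum_{0\le b_i<Q}z^bf_b^Q,\qquad w(z^bf_b^Q)\ge w(f)-n(Q-1)\eta .$$
Let $\tau:K\to K[[T_1,\dots,T_n]]$ be the Taylor homomorphism with $\tau(z_i)=z_i(1+T_i)$. Modulo the $T_i^Q$ we have $\tau(f)\equiv\sum(1+T)^bz^bf_b^Q$. Given $j\geq1$, take $j<Q\le pj$. It follows that the coefficients of $\tau(f)$ in degree $j$ have valuation at least $w(f)-np\eta j$.

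Let $\tilde w$ be the Gauss extension of $w$ to $K(T)$ with $\tilde w(T_i)=r$. We have shown that $\tau$ takes values in the completion of $K(T)$, and that $\tilde w\circ\tau=w$. The compositum $L=K(T)\,\tau(K)$ inside this completion is finite and separable over $K(T)$.

Choose $h=1/c_l$ with $w(h)=1$, and write $\varepsilon/2=i_0/j_0$ with positive integers $i_0,j_0$. The elements
$$\tau(y_i),\qquad \tau(h)/h,\qquad h^{i_0}/\tau(u)^{j_0}\tag{3.1}$$
of $L$ have nonnegative valuation.

*Step 2: passage to a divisorial valuation.* Take a primitive element $\zeta$ of $L/K(T)$. Replace it by $(\zeta-\zeta_0)/h^M$, where $M$ is large and $\zeta_0\in K(T)$ satisfies $\tilde w(\zeta-\zeta_0)>M$. Expanding polynomials around $\zeta_0$ gives two facts. The irreducible polynomial of the new $\zeta$ can be scaled to the form $Z+\sum_jP_jZ^j$ with all $\tilde w(P_j)>0$. Each element (3.1) is a polynomial in $\zeta$ with $\tilde w$-integral coefficients in $K(T)$.

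Write all these coefficients as quotients of polynomials in $T$. Compare each monomial of a numerator with a monomial of least valuation in the denominator. The inequalities just stated then follow from finitely many inequalities $w(f)\ge s\,w(h)$ with $f\in K$ and $s\in\mathbb Q$. These say that certain elements of $K$ lie in the valuation ring $\mathcal O_w$.

Choose a normal finitely generated $k$-subalgebra of $\mathcal O_w$ with fraction field $K$, containing these elements and $h$. Since $h$ is not a unit, it vanishes along a prime divisor. Let $v$ be its valuation, normalized by $v(h)=1$, and let $\tilde v$ be the Gauss extension with $\tilde v(T_i)=r$.

The same inequalities on coefficients hold for $\tilde v$. By Hensel's lemma, $L$ embeds in the $\tilde v$-completion of $K(T)$, and the elements (3.1) are integral there. This makes $\tilde v$ a divisorial valuation of $L$. The valuation $v'=\tilde v\circ\tau$ of $K$ satisfies
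$$v'(y_i)\ge0,\qquad \ell(v')\ge v'(h)\ge1,\qquad v'(u)\le\varepsilon/2 .$$
It is a nontrivial restriction of a divisorial valuation, so it is divisorial by Abhyankar's inequality.

*Step 3: the discrepancy of $v'$.* Let $d\log x$ generate the logarithmic top forms at $v'$, and write $d\log z=J\,d\log x$. Apply $\tau$ and evaluate on the derivations $T_i\partial/\partial T_i$ of $L/K$. We obtain
$$\prod_i\frac{T_i}{1+T_i}=\tau(J)\det\left(\frac{T_i\,\partial\tau(x_j)/\partial T_i}{\tau(x_j)}\right).$$
These derivations do not decrease $\tilde v$, so $v'(J)\le nr$. Hence $a(v')\le\varepsilon/2+2nr<\varepsilon\ell(v')$, a contradiction. ∎

### 3.3. Volume estimates

*Proof of Proposition 3.1.* Fix a bound on the $|y_i|$. For $m\geq1$, let $V_m\subset V(F)$ be the compact set where this bound holds and $\max|c_j|=q^m$. It suffices to show that $\mathrm{vol}(V_m)$ decays exponentially. We estimate two kinds of subsets. In both cases we use the change of variables inequality $\int_A|df_1\wedge\dots\wedge df_n|\le\deg(f)\,\mathrm{vol}(f(A))$ for generically étale maps $f$.

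(a) *If $0\neq f\in F[V]$ and $M$ is large, then $V_m\cap\{|f|<q^{-Mm}\}$ has volume $O(q^{-m})$.*

The forms $dc_I$ with $|I|=n$ generate $\omega_V$. So $|\Omega|^{1/2}\le q^{M_0m}\sum_I|dc_I|$ on $V_m$, for a constant $M_0$. If $dc_I\ne0$, then $f$ is algebraic over $F(c_I)$, so it divides a nonzero polynomial $P(c_I)$. On our set, $|P(c_I)|\le q^{(M_1-M)m}$ for a constant $M_1$. Finally, there is $\gamma>0$ such that
$$\mathrm{vol}\{z\in F^n:\ |z|\le q^m,\ |P(z)|\le s\}\le Cq^{nm}s^\gamma\qquad(0<s\le1).$$
This follows by induction on $n$, according to whether the leading coefficient in the last variable is smaller than $s^{1/2}$. Taking $M$ large proves (a).

(b) *Let $\Omega=u\,(d\log z)^2$ with $z_i\in K^\times$, and fix $M$. The set where $|u|<q^{-\varepsilon m/2}$ and $q^{-Mm}<|z_i|<q^{Mm}$ has volume $O(m^nq^{-\varepsilon m/4})$.*

The $z_i$ are defined over a finite extension $F'/F$. In a basis $(b_j)$ of $F'$, write $z_i=\sum b_jz_{ij}$ with $z_{ij}\in F(V)$. At $F$-points, $|z_i|$ is comparable to $\max_j|z_{ij}|$. On a level set $\{|z_i|=r_i\}$ we therefore have
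$$|d\log z|\le C(r_1\cdots r_n)^{-1}\sum_{j_1,\dots,j_n}|dz_{1j_1}\wedge\dots\wedge dz_{nj_n}|,\qquad |z_{ij}|\le Cr_i .$$
So the integral of $|d\log z|$ over a level set is uniformly bounded. There are $O(m^n)$ level sets, which proves (b).

Now consider the compact space of semivaluations $w:k[V]\to\mathbb R\cup\{\infty\}$, trivial on $k^\times$, with $w(y_i)\ge0$ and $\ell(w)=1$. If $w$ is infinite on a nonzero function, then by taking norms it is infinite on some nonzero $f\in F[V]$. It then lies in the open set $\{w(f)>M\}$, with $M$ as in (a). Otherwise, by Lemma 3.2, it has a neighbourhood on which $w(u)>\varepsilon/2$ and $|w(z_i)|<M$, for suitable $z$ and $M$. Choose a finite subcover.

For large $m$, the corresponding sets (a) and (b) cover $V_m$. Otherwise there would be a sequence of uncovered points $x_m$, and an ultrafilter limit of $f\mapsto-\frac1m\log_q|f(x_m)|$ would be a semivaluation outside the subcover. The proposition follows. ∎

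## 4. Square integrability

### 4.1. A two-form

Let $R$ be a geometric discrete valuation ring with uniformizer $\varpi$ and fraction field $K$, and let $h\in G(K)$. The lattices $\mathfrak g_1=\mathfrak g\otimes R$ and $\mathfrak g_2=\mathrm{Ad}(h^{-1})\mathfrak g_1$ are self-dual. For $u,u'\in\mathfrak g_1+\mathfrak g_2$, choose decompositions $u=u_1+u_2$ and $u'=u_1'+u_2'$, and put
$$\beta(u,u')=(u_2,u'_1)\in K/R .$$
This does not depend on the choices. It is a perfect pairing between $(\mathfrak g_1+\mathfrak g_2)/\mathfrak g_1$ and $(\mathfrak g_1+\mathfrak g_2)/\mathfrak g_2$, and
$$\beta(u,u')+\beta(u',u)\equiv(u,u').\tag{4.1}$$

Let $\theta=h^{-1}dh$. The Cartan decomposition $h=h_2\varpi^\nu h_1$, with $h_i\in G(R)$, gives
$$\theta=\mathrm{Ad}(h^{-1})(dh_2\,h_2^{-1})+\mathrm{Ad}(h_1^{-1})(\nu)\,d\log\varpi+h_1^{-1}dh_1.\tag{4.2}$$
Thus $\theta=\theta_1+\theta_2$ with $\theta_i\in\Omega^1_R(\log)\otimes\mathfrak g_i$. Define $\gamma(h)\in\Omega_K^2/\Omega^2_R(\log)$ to be the class of $(\theta_2\wedge\theta_1)$. It is the kind of two-form that appears in the Polyakov–Wiegmann identity. On logarithmic derivations,
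$$\gamma(h)(\xi,\xi')=\beta(\theta(\xi),\theta(\xi'))-\beta(\theta(\xi'),\theta(\xi)).\tag{4.3}$$

**Lemma 4.1.** *Let $U$ be a smooth affine curve over $R$, and let $h\in G(U_K)$. There is a regular two-form $\gamma_0\in\Omega^2_{U_K/k}$ with the following property. For every geometric discrete valuation ring $R'$ dominating $R$ and every $s\in U(R')$, the form $s^*\gamma_0$ represents $\gamma(s^*h)$.*

*Proof.* The graph of $\mathrm{Ad}(h)$ gives a rational map from the regular surface $U$ to a Grassmannian of $\mathfrak g\oplus\mathfrak g$. Resolve it by a sequence $\widetilde U\to U$ of blow-ups at closed points of the special fibre. On $\widetilde U$ the sheaf $\mathfrak g_1+\mathfrak g_2$ is locally free. Let $\Omega^j(\log)$ denote the forms over $k$ with logarithmic poles along the reduced special fibre.

By (4.2), applied at each component of that fibre, $\theta$ is a section of $\Omega^1(\log)\otimes(\mathfrak g_1+\mathfrak g_2)$. So it decomposes locally as $\theta_1+\theta_2$. The forms $(\theta_2\wedge\theta_1)$ glue to a section of $\Omega^2(\log)[1/\varpi]/\Omega^2(\log)$ on $\widetilde U$.

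We claim that $H^1(\widetilde U,\Omega^2(\log))=0$. For the blow-up of a crossing of two components, $\Omega^1(\log)$ pulls back isomorphically. For the blow-up of any other point, with exceptional curve $C$, it becomes $\mathcal O(C)\oplus\mathcal O\oplus\dots\oplus\mathcal O$ locally on the base. The first summand is generated by the differential of a parameter along the fibre, divided by an equation of $C$. Both $\mathcal O$ and $\mathcal O(C)$ have derived direct image $\mathcal O$. So no blow-up changes the cohomology of $\Omega^2(\log)$, and the claim follows because $U$ is affine.

Our section therefore lifts to a form $\gamma_0$ on $U_K$. Each $s$ lifts to $\widetilde U$ by properness, and logarithmic forms pull back to logarithmic forms. This gives the required property. ∎

**Lemma 4.2.** *If $h\in B(K)$, then $\gamma(h)=0$.*

*Proof.* Put $\nu=2\rho^\vee$ and $h_z=z^\nu hz^{-\nu}\in B(K[z])$, so that $h_0\in T(K)$. At the generic point of the special fibre of $\mathbb A^1_R$, the element $z^\nu$ is integral. Conjugation by it identifies $h_z^{-1}dh_z$ with
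$$\theta+(\mathrm{Ad}(h^{-1})\nu-\nu)\,d\log z .$$
The forms $(\theta,\nu)$ and $(\theta,\mathrm{Ad}(h^{-1})\nu)$ are logarithmic, because the invariant form on $\mathfrak b$ factors through $\mathfrak t$. Hence $\gamma(h_z)$ at this point is the pullback of $\gamma(h)$.

Let $\gamma_1\in\Omega_K^2$ represent $\gamma(h)$, and let $\gamma_0$ be given by Lemma 4.1 for $h_z$. Then $\gamma_0-\gamma_1$ is regular on $\mathbb A^1_K$ and logarithmic at the generic point of the special fibre. So it is logarithmic on $\mathbb A^1_R$. Restriction to $z=0$ gives $\gamma(h)=\gamma(h_0)=0$. ∎

### 4.2. The discrepancy estimate

Let $Y$ be an affine chart on which $\omega_{Y/\mathrm{Bun}}^2\otimes\pi^*\omega$ has a generator $\sigma$. The variety $V=Y\times_{\mathrm{Bun}}Y$ is smooth and affine, and $\Omega=\sigma\boxtimes\sigma$ is a generator of $\omega_V^2$. Let the $y_i$ be generators of $F[Y\times Y]$.

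Let $v$ be a divisorial valuation on a component of $V_k$ with $v(y_i)\ge0$. Let $R\subset K$ be its ring, and normalize $v(\varpi)=1$. The two maps $\operatorname{Spec}R\to Y$ give bundles $E_1,E_2$ on $X_R$ with Borel reductions along $S$, identified over $X_K$. Write $\mathfrak p_i=\mathfrak p_{E_i}$. Both are subsheaves of their common generic fibre $\mathfrak p_K$. Let $m$ be the length of $(\mathfrak p_1+\mathfrak p_2)/\mathfrak p_i$ at the generic point of the special fibre. It is the same for $i=1,2$.

**Proposition 4.3.** *We have $a(v)\ge e\,m$.*

*Proof.* Étale locally on $X_R$, trivialize $E_1$ and $E_2$ so that their Borel reductions become $B$. The identification is then a map $h$ from the generic fibre to $G$, with values in $B$ along $S$. Put $\theta=h^{-1}dh$.

Let $\Theta$ be the module of logarithmic derivations of $R/k$, acting on $X_R$ through the product structure. Let $\mathcal M\subset\mathfrak p_K$ be the coherent sheaf generated by $\mathfrak p_1+\mathfrak p_2$ and the $\theta(\xi)$ for $\xi\in\Theta$. It does not depend on the trivializations. By (4.2), the quotient $\mathcal M/(\mathfrak p_1+\mathfrak p_2)$ has finite length. Put $Q_i=\mathcal M/\mathfrak p_i$, and let $\chi(Q_i)$ be the Euler characteristic computed with lengths over $R$.

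*Step 1: $a(v)\ge-\chi(Q_1)-\chi(Q_2)$.* Let $\mathcal T_i$ be the two pullbacks of the tangent bundle of $Y$ to $R$. Consider the Atiyah extensions
$$0\to\mathfrak p_i\to\mathcal A_i\to\mathcal T_i\otimes\mathcal O\to0 .$$
Let $\mathcal A$ be the pushout of $\mathcal A_1\oplus\mathcal A_2$ along the difference map $\mathfrak p_1\oplus\mathfrak p_2\to\mathcal M$. A tangent vector to $V$ is a pair of tangent vectors to $Y$ with an isomorphism between the two deformations. So $H^0(\mathcal A)$ is a lattice in the tangent space to $V$ at $\operatorname{Spec}K$.

In our trivializations, a vector $\xi\in\Theta$ has integral components in $\mathcal T_1$ and $\mathcal T_2$, and its remaining component is $\pm\theta(\xi)\in\mathcal M$. Hence $\Theta\subset H^0(\mathcal A)$.

The maps $\mathcal T_i\to H^1(\mathfrak p_i)$ are onto because $Y$ is a chart. The map $H^1(\mathfrak p_1\oplus\mathfrak p_2)\to H^1(\mathcal M)$ is onto because $\mathcal M/(\mathfrak p_1+\mathfrak p_2)$ has finite length. We get an exact sequence
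$$0\to H^0(\mathcal M)\to H^0(\mathcal A)\to\mathcal T_1\oplus\mathcal T_2\to H^1(\mathcal M)\to0 .$$
By construction, $\Omega$ generates the dual of the lattice
$$(\det\mathcal T_1\otimes\det\mathcal T_2)^2\otimes\det R\Gamma(\mathfrak p_1)\otimes\det R\Gamma(\mathfrak p_2).$$
Since $\det R\Gamma(\mathfrak p_i)=\varpi^{\chi(Q_i)}\det R\Gamma(\mathcal M)$, this lattice equals $\varpi^{\chi(Q_1)+\chi(Q_2)}(\det H^0(\mathcal A))^2$. The number $a(v)$ is the valuation of $\Omega$ on $(\det\Theta)^2$, so the inequality follows.

*Step 2: the pairing extends.* At the generic point of the special fibre, $\beta$ pairs $Q_1$ perfectly with $Q_2$. We claim that on all of $X_R$ it takes values in
$$\mathcal N=\mathcal O(-S)[1/\varpi]/\mathcal O(-S).$$
A class lies in $\mathcal N$ if it is locally represented by a function that is regular on the generic fibre and has integral restriction to $S$. Call such a function admissible.

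For local sections $u,u'$ of $\mathcal M$, the function $(u,u')$ is admissible. Indeed, along $S$ both sections lie in $\mathfrak b_K$ and have integral image in $\mathfrak t$.

We check the claim on generators. If $u$ or $u'$ lies in $\mathfrak p_1$ or in $\mathfrak p_2$, then $\beta(u,u')$ is $0$ or $(u,u')$. If $u=\theta(\xi)$ and $u'=\theta(\xi')$, then (4.1), (4.3) and Lemma 4.1 give
$$2\beta(u,u')\equiv(u,u')+\gamma_0(\xi,\xi').$$
The last term is regular on the generic fibre. By Lemmas 4.1 and 4.2, the restriction of $\gamma_0$ to $S$ is logarithmic. Since $\xi,\xi'$ are tangent to $S$, this term is admissible too. As $p\ne2$, the claim follows.

*Step 3: duality.* The $Q_i$ have no nonzero subsheaves of finite length, since the $\mathfrak p_i$ are locally free. So $\beta$ embeds $Q_1$ in
$$Q_2^\vee=\mathcal Hom(Q_2,\mathcal N)=\mathcal Ext^1(Q_2,\mathcal O(-S)),$$
with cokernel of finite length. The sheaf $Q_2$ has a filtration whose quotients are $m$ line bundles $L$ on the special fibre. Then $Q_2^\vee$ is filtered by the line bundles $L^{-1}(-S)$. By Riemann–Roch, $\chi(L)+\chi(L^{-1}(-S))=-e$. Therefore
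$$\chi(Q_1)\le\chi(Q_2^\vee)=-\chi(Q_2)-e\,m .$$
Together with Step 1, this proves the proposition. ∎

*Proof of Theorem 1.1.* We may assume that the test density $\varphi$ lives on a chart $Y$ as above. Choose a faithful representation $G\subset\mathrm{SL}(\Pi)$. Then $V$ is closed in the linear scheme over $Y\times Y$ parametrizing homomorphisms between the two associated vector bundles. So we can take the generators $c_j$ to be the $y_i$ together with functions linear in the homomorphism.

Let $v$ be as above, and let $\nu$ be the Cartan coweight of $h$ at the generic point of the special fibre. Then $m=\sum_{\alpha>0}|\langle\alpha,\nu\rangle|$. Hence, for an integer $C$ depending only on $\Pi$, the map $\varpi^{Cm}h:\Pi_{E_1}\to\Pi_{E_2}$ is regular at that point, and so on all of $X_R$. Thus $\ell(v)\le Cm$.

By Proposition 4.3, the hypothesis of Proposition 3.1 holds with $\varepsilon=e/C$. The $y_i$ are bounded on the support of $\varphi\boxtimes\varphi$, and this density is at most a constant times $|\Omega|^{1/2}$. Therefore
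$$\|\pi_*\varphi\|^2=\int_{V(F)}\varphi\boxtimes\varphi<\infty .\qquad∎$$

## 5. Hecke operators

### 5.1. Reduction theory

**Lemma 5.1.** *There is a quasi-compact open substack $\mathcal U\supset\mathrm{Bun}^\circ$ such that every $E\in\mathrm{Bun}(F)\setminus\mathcal U(F)$ admits an $F$-homomorphism $\kappa:\mathbb G_m\to\mathrm{Aut}(E)$ with the following properties. The induced grading $\mathfrak p_E=\bigoplus\mathfrak p_j$ is nontrivial, its nonzero weights are prime to $p$, and $H^1(\mathfrak p_j)=H^0(\mathfrak p_{-j})=0$ for $j>0$.*

*Proof.* By [Ha], there is $c$ such that every $G$-bundle on $X_k$ has a $B$-reduction whose simple root line bundles have degrees at least $-c$. Fix a large $c'$. The bundles admitting such a reduction with all these degrees at most $c'$ form a bounded family. Let $\mathcal U$ contain this family, with all its Borel reductions at $S$, and $\mathrm{Bun}^\circ$.

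For $E$ outside $\mathcal U$, some simple root $\alpha_i$ has degree greater than $c'$. Let $P$ be the corresponding maximal parabolic subgroup. If $c'$ is large, all roots of its unipotent radical $U_P$ have degree greater than $e$.

Embed $G/P$ in $\mathbb P(\Pi)$ for a Weyl module $\Pi$. Every weight of $\Pi$ other than the highest differs from the highest by a sum of simple roots involving $\alpha_i$. So for large $c'$ the highest weight line is the first step of the Harder–Narasimhan filtration of $\Pi_E$. This filtration is defined over $F$, and hence so is the $P$-reduction.

Grade $\mathfrak g$ by the cocharacter $|\pi_1(G_{\rm ad})|\,\omega_i^\vee$, where $\omega_i^\vee$ is the fundamental coweight. Its nonzero weights are prime to $p$. For $j>0$ the associated graded bundles satisfy $H^1(\mathfrak g_j(-S))=H^0(\mathfrak g_{-j})=0$.

Induction along the filtration of $U_P$ now shows two things. The $P$-bundle reduces to the Levi subgroup, which defines $\kappa$. Sections of the twisted group $U_P$ can be prescribed arbitrarily at $S$. At each marked point, the parabolic and the given Borel subgroup contain a common maximal torus, and the Levi subgroups of the parabolic are conjugate under $U_P(F)$. So a conjugate of $\kappa$ preserves all the Borel reductions. The vanishing statements follow from $\mathfrak g_j(-S)\subset\mathfrak p_j\subset\mathfrak g_j$. ∎

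**Lemma 5.2.** *There is a test density $\varphi_0$ on a chart $Y_0$ such that every $E\in\mathcal U(F)$ is the image of a point where $\varphi_0>0$.*

*Proof.* By Lemma 2.2, there is a sequence of compact open subsets of charts whose images increase and eventually contain the image of any compact subset of any chart. So it suffices to show that every sequence in $\mathcal U(F)$ has a subsequence lying in the image of a compact set.

Let $\mathbb F$ be a nonprincipal ultrapower of $F$, and $\mathbb O\subset\mathbb F$ the ring of bounded elements. This is a valuation ring with residue field $F$ and divisible value group. Since $\mathcal U$ has finite type, our sequence defines $E\in\mathcal U(\mathbb F)$. It is enough to extend $E$ to $X_{\mathbb O}$. Indeed, an $\mathbb O$-point of $\mathrm{Bun}$ lifts to an affine chart, where it is represented by a bounded sequence. By Łoś's theorem, infinitely many terms of that sequence are isomorphic to the corresponding terms of ours.

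We first reduce $E$ over $\mathbb F(X)$ to a finite subgroup, by the argument of [CGR]. It reduces to $N(T)$, because the twisted group has a maximal torus. Let $\widetilde W\subset N(T)$ be the Tits subgroup, which maps onto $W$ with kernel in $T[2]$. The quotient of our $N(T)$-torsor by $T[2]\widetilde W$ is a torsor under a torus split by an extension of degree dividing $|W|$. Its class is killed by $|W|$. Hence $E$ reduces to the finite étale group $\Gamma=T[2|W|]\,\widetilde W$, whose order is prime to $p$.

The Gauss valuation of $\mathbb F(X)$ has divisible value group, so its inertia groups are pro-$p$. They therefore act trivially on the $\Gamma$-torsor, which extends over the valuation ring. This ring is the union of the rings $\mathcal O(X_{\mathbb O}\setminus D)$ over ample relative effective Cartier divisors $D$. So $E$ extends over some $X_{\mathbb O}\setminus D$.

Embed $G\subset\mathrm{GL}_N$. After enlarging $D$, the associated vector bundle is trivial on $X_{\mathbb O}\setminus D$, and on $X_{\mathbb F}$ it lies between $\mathcal O(-D)^N$ and $\mathcal O(D)^N$. By properness of the Quot scheme it extends to a vector bundle on $X_{\mathbb O}$.

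Since $\mathrm{GL}_N/G$ is affine, the $G$-structure is a section of an affine $X_{\mathbb O}$-scheme, given over $X_{\mathbb F}\cup(X_{\mathbb O}\setminus D)$. Functions on this set extend to $X_{\mathbb O}$, because $D$ is flat over $\mathbb O$. So the $G$-structure extends. The Borel reductions extend by properness of $G/B$. ∎

Let $\psi$ be the orbital integral of $\varphi_0$. It is positive and lower semicontinuous on $\mathrm{Bun}^\circ(F)$, and $\psi\in\mathcal H$ by Theorem 1.1.

### 5.2. Boundedness

For a test density $\varphi$, let $[\varphi]\in[0,\infty]$ be the least $C$ with $\pi_*\varphi\le C\psi$. Call a decreasing sequence of test densities $\varphi_l$ on $Y$ *negligible* if it tends to zero almost everywhere on $Y_E(F)$ for every $E\in\mathcal U(F)$.

**Proposition 5.3.** *For every test density, $[\varphi]<\infty$. For every negligible sequence, $[\varphi_l]\to0$.*

*Proof.* Call a point of a chart good if both assertions hold for densities supported in some neighbourhood of it. By compactness of supports, it suffices to show that all points are good.

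The map of Lemma 2.2 sends a negligible sequence to a sequence that decreases to zero at every point over $\mathcal U$. So goodness depends only on the image $E\in\mathrm{Bun}(F)$. Every $E\in\mathcal U(F)$ is good: transfer to the part of $\{\varphi_0>0\}$ over $\mathcal U$ and apply Dini's theorem. For the remaining $E$ we use induction on $h^0(\mathfrak p_E)$.

Take $\kappa$ from Lemma 5.1. In a presentation $[Y'/\mathrm{GL}_N]$ it fixes a point $y\in Y'(F)$ over $E$. By Sumihiro's theorem, $y$ has an invariant affine neighbourhood. This neighbourhood has an equivariant map to $T_yY'$, étale at $y$. Take the preimage of a graded subspace mapping isomorphically to $H^1(\mathfrak p_E)$. After passing to an invariant open subset, we obtain a chart $Y\ni y$ with a $\mathbb G_m$-action over $\mathrm{Bun}$ and an equivariant étale map $Y\to H^1(\mathfrak p_E)$.

Identify a small neighbourhood $O\subset Y(F)$ of $y$ with a polydisc in $H^1(\mathfrak p_E)$, using homogeneous coordinates. All weights are nonpositive, so $\delta=\kappa(t)^{-1}$ maps $O$ into itself.

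Points of $O$ outside the weight zero subspace are good. Indeed, at each point the kernel of $T_{Y/\mathrm{Bun}}\to T_Y$ is $H^0(\mathfrak p)$. This map vanishes at $y$. Its image contains the vector field generating the $\mathbb G_m$-action, which is nonzero outside the weight zero subspace because the weights are prime to $p$. So $h^0$ is smaller there, and the induction hypothesis applies.

Choose a test density $\varphi$ with support $O$. After shrinking $O$ we have $\delta^*\varphi=\vartheta\varphi$ on $O$, where the constant $\vartheta$ is computed on the fibre of $\Lambda_Y$ at $y$:
$$\vartheta^2=|\det(\delta\,|\,H^1(\mathfrak p_E))|\cdot|\det(\delta\,|\,H^0(\mathfrak p_E))|=\prod_{j>0}q^{\,j(\chi(\mathfrak p_j)+\chi(\mathfrak p_{-j}))}.$$
At each marked point, exactly one of any two opposite roots belongs to the Borel subalgebra. So Riemann–Roch gives $\chi(\mathfrak p_j)+\chi(\mathfrak p_{-j})=-e\operatorname{rk}\mathfrak p_j$. Hence $\vartheta<1$, and the weight zero subspace is proper.

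Put $\Sigma=O\setminus\delta O$. Up to a null set, $O$ is the disjoint union of the $\delta^j\Sigma$. Orbital integrals are invariant under $\delta$, so for $J\ge0$
$$[1_{\delta^JO}\,\varphi]=\frac{\vartheta^J}{1-\vartheta}\,[1_\Sigma\,\varphi].$$
The right side is finite, since $\Sigma$ is compact and consists of good points. It tends to zero as $J\to\infty$. Each $O\setminus\delta^JO$ is also compact and consists of good points. Both assertions follow for $O$. ∎

**Proposition 5.4.** *The operators $H_\lambda(x)$ are bounded and commute, and $H_\lambda(x)^*=H_{-w_0\lambda}(x)$.*

*Proof.* Lemma 2.3 and Proposition 5.3 give $H_\lambda(x)\psi\le C\psi$ and $H_{-w_0\lambda}(x)\psi\le C\psi$. For nonnegative $f,f'\in\mathcal H$, the Cauchy–Schwarz inequality on $\mathcal Z_\lambda(F)$ gives
$$\langle H_\lambda(x)f,f'\rangle^2\le\int f'^2\,\frac{H_\lambda(x)\psi}{\psi}\cdot\int f^2\,\frac{H_{-w_0\lambda}(x)\psi}{\psi}\le C^2\|f\|^2\|f'\|^2 .$$
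This is the Schur test, and it proves boundedness. The identities of Section 2.3 now extend to $\mathcal H$ by linearity. ∎

### 5.3. Compactness

**Proposition 5.5.** *If $\lambda$ is nonzero on each simple factor of $G$, then $H_\lambda(x)$ is compact.*

*Proof.* Put $\mu=\lambda-w_0\lambda$. By (2.2),
$$A:=H_{n\mu}(x)=(H_\lambda(x)^*H_\lambda(x))^n,$$
so it suffices to prove that $A$ is compact for one $n\geq1$.

By Lemma 5.6 below, we can choose $n$ so that $(\pi_1,\pi_2):\mathcal Z_{n\mu}\to\mathrm{Bun}\times\mathrm{Bun}$ is smooth on a dense open subset of every fibre of $\pi_1$ over $\mathcal U$. In particular, $A$ has a measurable kernel $\mathsf K(E,E')\geq0$. It is symmetric because $A$ is self-adjoint.

Apply Lemma 2.3 to $n\mu$ and $\varphi_0$. Let $Z^\circ\subset Z$ be the preimage of the open substack of $\mathcal Z_{n\mu}$ where $(\pi_1,\pi_2)$ is smooth and $\pi_2$ lands in $\mathrm{Bun}^\circ$. It is dense in every fibre over $\mathcal U$. Exhaust $Z^\circ(F)$ by increasing compact open sets $O_l$. The sequence $(1-1_{O_l})\varphi_Z$ is negligible. So, given $\epsilon>0$, Proposition 5.3 provides $O=O_l$ with
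$$[(1-1_O)\varphi_Z]\le\epsilon .$$

Near the compact set $\pi_2(O)$, choose a locally constant half-density $\psi_1$ with $0<\psi_1\le\psi$. Then $1_O\varphi_Z/\pi_2^*\psi_1$ is a test density on the chart $Z^\circ$ of $\mathrm{Bun}\times\mathrm{Bun}$. Transfer it to products of charts by Lemma 2.2, and apply Proposition 5.3 in each factor. Its orbital integral is then at most $C\,\psi\boxtimes\psi$ for some $C$.

Adding the two contributions, we find that for almost every $E$ and all measurable $0\le f\le1$,
$$\int\mathsf K(E,\cdot)\,f\psi\le\epsilon\,\psi(E)+C\,\psi(E)\int f\psi^2 .$$
Put $\mathsf R=\max(\mathsf K-C\,\psi\boxtimes\psi,\,0)$. Taking $f$ to be the indicator function of $\{\mathsf R(E,\cdot)>0\}$ gives $\int\mathsf R(E,\cdot)\psi\le\epsilon\psi(E)$. Since $\mathsf R$ is symmetric, the Schur test shows that its operator has norm at most $\epsilon$.

The remaining kernel satisfies $0\le\mathsf K-\mathsf R\le C\,\psi\boxtimes\psi$. It is Hilbert–Schmidt because $\psi\in\mathcal H$. Thus $A$ is a norm limit of compact operators. ∎

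**Lemma 5.6.** *Let $\mu$ be dominant and nonzero on each simple factor. For large $n$, the smooth locus of $\mathcal Z_{n\mu}\to\mathrm{Bun}\times\mathrm{Bun}$ is dense in every fibre of $\pi_1$ over $\mathcal U$.*

*Proof.* The tangent complex of $\mathcal Z_{n\mu}$ is $R\Gamma(\mathfrak p_E\cap\mathfrak p_{E'})[1]$. So the map is smooth at $(E,E')$ exactly when $H^1(\mathfrak p_E+\mathfrak p_{E'})=0$.

Fix $E\in\mathrm{Bun}(k)$ and trivialize it on an étale neighbourhood of $x$, with coordinate $z$. For $h\in G(k[[z]])$, let $E_n$ be the modification of $E$ by $hz^{n\mu}$. The sheaves $\mathfrak p_E+\mathfrak p_{E_n}$ increase with $n$. So the duals of their $H^1$ form a decreasing chain in the finite-dimensional space $H^0(\mathfrak p_E^*\otimes\omega_X)$. An element $\Phi$ of the intersection annihilates $\mathrm{Ad}(h)\mathfrak g_{<0}((z))$, where $\mathfrak g$ is graded by $\mu$.

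The coordinates of $\Phi$ are algebraic over $k(X)$, and $k((z))$ has infinite transcendence degree over $k(X)$. Choose $h$ in the big cell, with coordinates algebraically independent over $k(X)$. Then $\Phi$ annihilates every conjugate of $\mathfrak g_{<0}$. These conjugates span $\mathfrak g$, so $\Phi=0$. Thus the map is smooth at $(E,E_n)$ for large $n$.

The images of the smooth loci under $\pi_1$ therefore form an increasing open cover of $\mathrm{Bun}$. One of them contains $\mathcal U$. The fibres of $\pi_1$ are geometrically irreducible, so the lemma follows. ∎

Propositions 5.4 and 5.5 prove Theorem 1.2.

### 5.4. Spectral decomposition

**Corollary 5.7.** *Let $G$ be simple, and let $\mathcal H_0$ be the common kernel of the $H_\lambda(x)$ with $\lambda\neq0$. Then $\mathcal H_0^\perp$ is an orthogonal direct sum of finite-dimensional joint eigenspaces of the Hecke operators.*

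*Proof.* Apply the spectral theorem for commuting compact normal operators to the family in Theorem 1.2. ∎

## References

[BK1] A. Braverman, D. Kazhdan, *Some examples of Hecke algebras for two-dimensional local fields*, Nagoya Math. J. (2006), 57–84.

[BK2] A. Braverman, D. Kazhdan, *Automorphic functions on moduli spaces of bundles on curves over local fields: a survey*, arXiv:2112.08139.

[BKP] A. Braverman, D. Kazhdan, A. Polishchuk, *Schwartz $\kappa$-densities for the moduli stack of rank 2 bundles on a curve over a local field*, arXiv:2401.01037.

[Ca] E. Canton, *Berkovich log discrepancies in positive characteristic*, arXiv:1711.03002.

[CGR] V. Chernousov, P. Gille, Z. Reichstein, *Resolving $G$-torsors by abelian base extensions*, arXiv:math/0404392.

[DG] V. Drinfeld, D. Gaitsgory, *Compact generation of the category of D-modules on the stack of $G$-bundles on a curve*, Camb. J. Math. 3 (2015).

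[EFK1] P. Etingof, E. Frenkel, D. Kazhdan, *Hecke operators and analytic Langlands correspondence for curves over local fields*, Duke Math. J. 172 (2023), 2015–2071.

[EFK2] P. Etingof, E. Frenkel, D. Kazhdan, *Analytic Langlands correspondence for $\mathrm{PGL}_2$ on $\mathbb P^1$ with parabolic structures over local fields*, Geom. Funct. Anal. 32 (2022), 725–831.

[GH] I. Glazer, Y. Hendel, *A lower bound on the analytic log-canonical threshold over local fields of positive characteristic*, arXiv:2511.01270.

[GL] S. Gaussent, P. Littelmann, *LS-galleries, the path model and MV-cycles*, arXiv:math/0307122.

[Ha] G. Harder, *Minkowskische Reduktionstheorie über Funktionenkörpern*, Invent. Math. 7 (1969).

[Kl] D. Klyuev, *Analytic Langlands correspondence for $\mathrm{PGL}_2(\mathbb C)$ on a genus one curve with parabolic structures*, arXiv:2311.13030.

[KP] D. Kazhdan, A. Polishchuk, *$L^2$-property for algebraic stacks over local non-archimedean fields*, arXiv:2601.14557.

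[Po] A. Polishchuk, *Compactness of Hecke operators for $\mathrm{PGL}_2$-bundles over local fields*, arXiv:2612.36478.

[Ri] T. Richarz, *Schubert varieties in twisted affine flag varieties and local models*, arXiv:1011.5416.

[Te] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, arXiv:1410.3079.
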